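\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Subconvexity bounds without self-duality]
{Subconvexity bounds for $GL(2)\times GL(3)$ $L$-functions
without self-duality by a short second moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F66, 11F67, 11M41}
\keywords{$GL(3)\times GL(2)$; Rankin-Selberg $L$-function;
subconvexity bound; second moment; period integral; lattice points}

\begin{abstract}
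Let $f$ be a fixed Hecke-Maass cusp form for $SL(3,\Z)$, self-dual or
not. We show that the second moment of $L(1/2,f\times u)$, over the
Hecke-Maass cusp forms $u$ for $SL(2,\Z)$ with spectral parameter within
$T^{3/5}$ of $T$, is $O(T^{12/5+\eps})$. In particular
$L(1/2,f\times u)\ll k^{6/5+\eps}$ when $u$ has Laplace eigenvalue
$1/4+k^2$. McKee, Sun and Ye obtained the exponent $4/3$ for self-dual
$f$, and for general $f$ the best exponent in the literature is Han's
$9/7$. The proof restricts to $GL(2)$ a vector that is almost invariant
under a long piece of a unipotent group, and reduces the moment to a
count of lattice points near plane curves.
\end{abstract}

\maketitle

\section{Introduction}

An automorphic $L$-function of analytic conductor $C$ is
$O(C^{1/4+\eps})$ on the critical line by convexity, and it is expected
to be $O(C^\eps)$. The subconvexity problem is to lower the exponent
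$1/4$ as far as one can. We study it for $L(s,f\times u)$, where $f$ is
a fixed Hecke-Maass cusp form for $SL(3,\Z)$ and $u$ is one for
$SL(2,\Z)$ with Laplace eigenvalue $1/4+k^2$. Here convexity gives
$O(k^{3/2+\eps})$.

The strongest bounds for these functions have needed an extra
hypothesis. If $f$ is self-dual, then $L(1/2,f\times u)\geq0$ by Lapid
\cite{La}, so a first moment controls each of its terms. For such $f$,
McKee, Sun and Ye \cite{MSY} sharpened the work of Li \cite{Li} to
\begin{equation}\label{first}
\sum_j e^{-(t_j-T)^2/M^2}L\Big(\frac12,f\times u_j\Big)
+\frac1{4\pi}\int_\R e^{-(r-T)^2/M^2}
\Big|L\Big(\frac12-ir,f\Big)\Big|^2dr\ll T^{1+\eps}M
\end{equation}
for $T^{1/3+\eps}\leq M\leq T^{1/2}$, the sum being over even forms.
They deduced that $L(1/2,f\times u)\ll k^{4/3+\eps}$. For other $f$, or
away from the central point, positivity is not available. In this paper
we remove both restrictions by bounding the second moment over the same
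windows.

\begin{theorem}\label{main}
Let $f$ be any fixed Hecke-Maass cusp form for $SL(3,\Z)$. Let $u_j$ run
over a Hecke basis of the even and odd Maass cusp forms for $SL(2,\Z)$,
with Laplace eigenvalues $1/4+t_j^2$, $t_j>0$. If $T$ is large,
$1\leq M\leq T^{3/5}$ and $|t|\leq T/2$, then
\begin{multline}\label{second}
\sum_j e^{-(t_j-T)^2/M^2}\Big|L\Big(\frac12+it,f\times u_j\Big)\Big|^2\\
+\frac1{4\pi}\int_\R e^{-(r-T)^2/M^2}
\Big|L\Big(\frac12+it+ir,f\Big)L\Big(\frac12+it-ir,f\Big)\Big|^2dr
\ll_{\eps,f}T^{12/5+\eps}.
\end{multline}
\end{theorem}

This is a gain for self-dual forms as well. For them and for $t=0$, the
results of \cite{MSY} bound the left side of \eqref{second} by
$T^{7/3+\eps}M$. The range in \eqref{first} was later extended by Nunes
\cite{Nu}, by Lin, Nunes and Qi \cite{LNQ}, and by Dasgupta, Leung and
Young \cite{DLY}. The last authors reach $M\geq T^{1/7}$, which gives
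$T^{15/7+\eps}M$ in \eqref{second}. Theorem \ref{main} is stronger than
this once $M>T^{9/35}$, and so on the whole range of \cite{MSY}.

Keeping one term of \eqref{second} gives a subconvexity bound.

\begin{cor}\label{sub}
Let $f$ be any fixed Hecke-Maass cusp form for $SL(3,\Z)$, and $u$ a
Hecke-Maass cusp form for $SL(2,\Z)$ with Laplace eigenvalue $1/4+k^2$,
$k>0$. For $|t|\leq k/2$,
\[
L\Big(\frac12+it,f\times u\Big)\ll_{\eps,f}k^{6/5+\eps}.
\]
\end{cor}

Without self-duality, subconvexity in the $k$ aspect was first proved by
Kumar \cite{Ku}, who used the delta method of Munshi \cite{Mu} and
obtained the exponent $3/2-1/51$. Huang \cite{Hu} reached $27/20$, and
Han \cite{Ha} has recently reached $9/7$. Our exponent $6/5$ is the one
proved in \cite{LNQ} for self-dual $f$ at the central point. From the
other subconvexity bound of \cite{MSY}, for $L(1/2+it,f)$, self-duality
had already been removed by Aggarwal, Leung and Munshi \cite{ALM}.

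Theorem \ref{main} also limits the number of large values.

\begin{cor}\label{large}
Let $f$, $T$ and $t$ be as in Theorem \ref{main}, and let $V>0$. The
number of $j$ with $|t_j-T|\leq T^{3/5}$ and
$|L(1/2+it,f\times u_j)|\geq V$ is $O_{\eps,f}(T^{12/5+\eps}V^{-2})$.
\end{cor}

The window contains about $T^{8/5}$ forms. Thus the Weyl bound
$O(T^{1+\eps})$ holds for all but $O(T^{2/5})$ of them.

We do not reach the Weyl bound for every form. We also do not shorten
the window in \eqref{first} itself. For self-dual $f$ and $t=0$, the
individual bound $O(k^{8/7+\eps})$ of \cite{DLY} remains stronger than
Corollary \ref{sub}.

The proof bounds \eqref{second} by the norm of the restriction to $GL(2)$
of a vector $\phi$ in the representation generated by $f$. This link
between second moments and restriction norms was used by Li and Young
\cite{LY} and by Blomer \cite{Bl}. We thicken the $GL(2)$-orbit by a set
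under which $\phi$ is almost invariant, and count how often the
thickened orbit overlaps itself. Here we follow the ideas of Bernstein
and Reznikov \cite{BR}, Nelson and Venkatesh \cite{NV}, and above all
Nelson \cite{Ne}, although everything we need is computed directly.

There is no Hecke amplifier. Since $f$ is fixed, the vector $\phi$ is
localized at a nilpotent element, and its translate can be made almost
invariant under a long piece of the centralizer of that element.
Amplification along a unipotent flow goes back to Venkatesh \cite{Ve}.
What remains is a count of lattice points. We bound it sharply in
Proposition \ref{count}, using the average over the center of $GL(2)$.

Throughout, $\eps>0$ is arbitrarily small and $B$ is arbitrarily large,
and both may change from line to line. Implied constants may depend on
$f$, $\eps$ and $B$. We write $e(x)=e^{2\pi ix}$ and $d^\times y=dy/|y|$.

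\section{Lattice points}

Let $\rho$ be large. For $x\in\R^2$ put
$\|x\|=\max(|x_1|/\rho,|x_2|)$. Balls in this section are taken in this
norm, so a ball of radius $s$ has area $4\rho s^2$.

Suppose that a lattice has covolume $\Delta$ and no nonzero vector of
norm less than $s_0$. Let $\mathcal B$ be a symmetric convex set inside
the ball $\|x\|\leq s$. Then the number of nonzero lattice points in
$\mathcal B$ is
\begin{equation}\label{geom}
\ll s/s_0+\operatorname{area}(\mathcal B)/\Delta.
\end{equation}
The first term applies if these points are collinear, and the second if
they are not. A translate of $\mathcal B$ contains no more lattice
points than $2\mathcal B$ does.

\begin{prop}\label{count}
Let $\eta>0$, $\alpha_0=\max(1,\eta/\rho,1/(\eta\rho))$ and
$\alpha\gg\alpha_0$. Let $\Lambda\subset\R^2$ be a lattice of covolume
$\eta^3$ with dual $\Lambda^*$. Assume that
\begin{equation}\label{minima}
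\|x\|\gg\frac{\eta^2}{\alpha\rho}\quad(0\neq x\in\Lambda),\qquad
\|y\|\gg\frac{\eta^{-2}}{\alpha\rho}\quad(0\neq y\in\Lambda^*).
\end{equation}
For $1/2\leq\mu\leq2$, let $R(\mu)$ be the number of
$(x,y,k_1,k_2)\in\Lambda\times\Lambda^*\times\Z^2$ such that, with
$\lambda=k_1+\mu x_1$ and $\nu=\mu/\lambda$,
\begin{gather}
k_1k_2\neq0,\qquad k_1k_2+x_1y_1+x_2y_2=1,\qquad
\|x\|+\|y\|\ll\rho,\qquad 0<\lambda\asymp1,\label{c1}\\
\lambda(k_2-y_1/\mu)=1+O(\rho^{-2}),\qquad
y_2=\nu^2x_2+O(\rho^{-1}).\label{c2}
\end{gather}
Then $\int_{1/2}^2R(\mu)\,d\mu\ll\rho^\eps\alpha_0\alpha^2$. The implied
constant depends only on $\eps$ and on those in the hypotheses.
\end{prop}

\begin{proof}
The substitution
\[
(x,y,k_1,k_2,\mu)\mapsto\big((-y_1,y_2),(-x_1,x_2),k_2,k_1,1/\mu\big)
\]
preserves the shape of the conditions and replaces $\eta$ by $1/\eta$.
So we may assume $\eta\geq1$. Fix a compact interval
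$I\subset(0,\infty)$ containing all possible values of $\nu$ and $\nu^2$.

Insert $k_1=\lambda-\mu x_1$ and $k_2=y_1/\mu+1/\lambda+O(\rho^{-2})$
into the equation in \eqref{c1}. This gives
\begin{equation}\label{y1}
y_1/\nu=\nu x_1-x_2y_2+O(|k_1|\rho^{-2})
=\nu x_1-\nu^2x_2^2+O(\rho^{-2}+\|x\|/\rho).
\end{equation}
Hence $y$ lies near a curve:
\begin{equation}\label{curve}
\|y-C_x(\nu^2)\|\ll1/\rho,\qquad
C_x(\xi)=(\xi x_1-\xi^{3/2}x_2^2,\ \xi x_2).
\end{equation}
We record four facts.

(a) Given $x$ and $y$, there are $O(\rho^\eps)$ pairs $(k_1,k_2)$. This
is the divisor bound, since $0<|k_1k_2|\ll\rho^4$.

(b) By \eqref{geom}, a ball of radius $O(1/\rho)$ contains
$\ll1+\alpha\eta^2+\eta^3/\rho\ll\alpha\eta^2$ points of $\Lambda^*$.

(c) For bounded $\theta$, the map $x\mapsto(x_1-\theta x_2^2,x_2)$ is
bi-Lipschitz on the strip $|x_2|\ll\rho$. In particular
$\|C_x(\xi)-C_x(\xi')\|\asymp|\xi-\xi'|\,\|x\|$ for $\xi,\xi'\in I$.

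(d) A quadruple with $x\neq0$ is counted for a set of $\mu$ of measure
$\ll(|k_1|\rho\|x\|)^{-1}$. Indeed, \eqref{curve} and (c) confine $\nu$
to an interval of length $\ll(\rho\|x\|)^{-1}$, and $1/\nu=x_1+k_1/\mu$.

\smallskip
\emph{The terms with $x=0$.} Here $k_1=k_2=1$, $y_1\ll\rho^{-2}$ and
$y_2\ll\rho^{-1}$. The vector $\eta^3(-y_2,y_1)$ lies in $\Lambda$ and
has norm $\ll\eta^3\rho^{-2}$. By \eqref{geom}, the number of such
terms is
\[
\ll1+\alpha\eta/\rho+(\eta/\rho)^3\ll\alpha_0\alpha^2.
\]

\smallskip
\emph{The terms with $x\neq0$ and $|x_1|\leq\rho\eta$.} By \eqref{geom},
there are $O(\alpha\rho X/\eta^2)$ such $x$ with $\|x\|\leq X$. After a
dyadic decomposition, it is therefore enough to show that a single $x$
of norm $X$ contributes
\begin{equation}\label{single}
\ll\rho^\eps\alpha\eta^2\min\big(1,(\rho X)^{-1}\big).
\end{equation}
For $X\leq1/\rho$ this follows from \eqref{curve}, (a) and (b).

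Let $X>1/\rho$. For a fixed quadruple put
$F(\mu)=(k_1+\mu x_1)(k_2-y_1/\mu)$. Whenever the quadruple is counted,
we have $F(\mu)=1+O(\rho^{-2})$ and, by \eqref{c2} and \eqref{y1},
\[
\mu F'(\mu)=\mu x_1(k_2-y_1/\mu)+y_1/\nu
=\nu(2x_1-\nu x_2^2)+O(X/\rho).
\]
Let $\nu_0$ minimize $|2x_1-\nu x_2^2|$ on $I$. For $\nu\in I$,
\[
|2x_1-\nu x_2^2|=|2x_1-\nu_0x_2^2|+x_2^2|\nu-\nu_0|
\gg(|x_1|+x_2^2)|\nu-\nu_0|\gg X^2|\nu-\nu_0|.
\]
Split according to $j-1\leq\rho X|\nu-\nu_0|<j$, where
$1\leq j\ll\rho X$. By \eqref{curve} and (a)--(c), each $j$ admits
$O(\rho^\eps\alpha\eta^2)$ quadruples.

Each of them is counted, with this $j$, for a set of $\mu$ of measure
$\ll(j\rho X)^{-1}$. For bounded $j$ this is (d). For larger $j$ we have
$|F'(\mu)|\gg jX/\rho$ on that set, while $F$ is at most two-to-one and
its values there lie in an interval of length $O(\rho^{-2})$. Summing
over $j$ proves \eqref{single}.

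\smallskip
\emph{The terms with $|x_1|>\rho\eta$.} Now $|k_1|\asymp|x_1|$. We
restrict to $X\leq\|x\|\leq2X$, where $\eta\leq X\ll\rho$, and we put
$\ell=1/(\eta X)$. Then
\[
\|C_x(\xi+\theta)-C_x(\xi)-\theta C_x'(\xi)\|\ll1/\rho
\qquad(\xi,\xi+\theta\in I,\ |\theta|\leq\ell).
\]
Suppose two points of $\Lambda^*$ lie within $O(1/\rho)$ of this short
arc. Their difference $w$ then satisfies $\|w\|\ll1/\eta$ and
\begin{equation}\label{line}
\|w-\theta C_x'(\xi)\|\ll1/\rho\quad\text{for some }\theta\in\R.
\end{equation}
Let $\omega(x,w)$ be the measure of the set of $\xi\in I$ for which
\eqref{line} holds. Averaging over the arcs, we see that the number of
$y$ within $O(1/\rho)$ of $C_x(I)$ is $\ll\ell^{-1}\sum_w\omega(x,w)$.
By (a) and (d), the present terms contribute
\begin{equation}\label{third}
\ll\frac{\eta}{\rho^{1-\eps}}
\sum_{\substack{w\in\Lambda^*\\ \|w\|\ll1/\eta}}S(w),\qquad
S(w)=\sum_x\frac{\omega(x,w)}{|x_1|}.
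\end{equation}
We claim that
\begin{equation}\label{Sw}
S(w)\ll\frac{\alpha\log\rho}{\eta^3s},\qquad s=\|w\|+1/\rho.
\end{equation}

A ball of radius $\eta$ contains $O(\alpha\rho/\eta)$ points of
$\Lambda$, by \eqref{geom}. The $x$ with
$j\rho\eta<|x_1|\leq(j+1)\rho\eta$ are covered by $O(X/\eta)$ such
balls. Hence
\begin{equation}\label{mass}
\sum_x|x_1|^{-1}\ll\alpha X\eta^{-3}\log\rho.
\end{equation}
This proves \eqref{Sw} when $s\ll1/\rho$. So we may assume that $s\rho$
exceeds a large constant, and then $|\theta|\asymp s/X$ in \eqref{line}.
Note that $C_x'(\xi)=(x_1-\frac32\xi^{1/2}x_2^2,x_2)$.

Consider first the $x$ with $|x_2|=\|x\|$. For them \eqref{line} gives
$|w_2|\asymp s$ and
\[
w_1/w_2=x_1/x_2-\tfrac32\xi^{1/2}x_2+O(1/s).
\]
Thus $\omega(x,w)\ll1/(sX)$, and \eqref{mass} gives the required bound.

The other $x$ have $|x_1|\asymp\rho X$. Fix $\xi$. By \eqref{line}, the
vector $C_x'(\xi)$ has norm $O(X)$ and lies within
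$O(X/(\rho s))=O(1/s)$ of the line $\R w$. Since $1/s\gg\eta$, this
region is covered by $O(X/(s\eta^2))$ balls of radius $\eta$. By (c), at
most $O(\alpha\rho X/(s\eta^3))$ vectors $x$ qualify. Dividing by
$\rho X$ and integrating over $\xi$ completes the proof of \eqref{Sw}.

Finally, for $1/\rho\leq s\ll1/\eta$ there are $O(\alpha\rho\eta^2s)$
vectors $w\in\Lambda^*$ of norm at most $s$, by \eqref{geom}. So
\eqref{third} is $O(\rho^\eps\alpha^2)$.
\end{proof}

\section{Background on automorphic forms}

Let $G=PGL(3,\R)\cong SL(3,\R)$ and $\mathcal X=SL(3,\Z)\backslash G$.
We embed $H=GL(2,\R)$ in $G$ by $h\mapsto\diag(h,1)$. A scalar multiple
of an element of $H$ is formed before this embedding. Let $N\subset G$
and $N_H\subset H$ be the upper unipotent groups, and put
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\bar n(p)=\begin{pmatrix}1&0\\p&1\end{pmatrix},\quad
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
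w_0=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
In the coordinates $h=\zeta a(y)\bar n(p)$, the invariant measure on
$N_H\backslash H$ is $|y|^{-1}d^\times\zeta\,d^\times y\,dp$.

Let $\pi\subset L^2(\mathcal X)$ be the space of smooth vectors in the
representation generated by $f$. For $\phi\in\pi$, let $W_\phi$ be its
Whittaker coefficient for the character $e(n_{12}+n_{23})$ of $N$. Then
\begin{equation}\label{fourier}
\phi(g)=\sum_{\gamma\in N_H(\Z)\backslash GL(2,\Z)}\ \sum_{m,n\geq1}
\frac{A(m,n)}{mn}W_\phi\big(\diag(mn,m,1)\gamma g\big),
\end{equation}
where $A(1,1)=1$; see \cite{Go,JPSS}. From Rankin-Selberg theory
(\cite[\S4]{JS}, \cite[\S4]{LM}) we have
\begin{equation}\label{RS}
\sum_{m^2n\leq x}|A(m,n)|^2\ll x,\qquad
\|\phi\|_2^2=c_f\int_{N_H\backslash H}|W_\phi(h)|^2dh,
\end{equation}
with $c_f>0$ independent of $\phi$.

Fix a multiple $\phi_0$ of a right translate of $f$ such that
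$W_0=W_{\phi_0}$ has $W_0(1)=1$. Since $\pi$ is unitary and generic, its
Langlands parameters have real parts in $(-1/2,1/2)$. The gauge estimate
for Whittaker functions (\cite{JPSS}, \cite[\S2]{LM}) then gives an
$\eps_0>0$ such that $W_0$ and each of its right derivatives $W$ satisfy
\begin{equation}\label{gauge}
W(hg)\ll(|g|+|g^{-1}|)^{O(1)}\mathcal G(h),\qquad
\mathcal G(h)=\frac{(y_1y_2)^{1/2+\eps_0}}{(1+y_1+y_2)^{5}}.
\end{equation}
Here $g\in GL(3,\R)$, $|\cdot|$ is the Euclidean norm, and
$h\in N_H\diag(y_1y_2,y_2)O(2)$.

For $g\in SL(3,\R)$, let $\hgt(g)$ be the reciprocal of the length of
the shortest nonzero vector in $\Z^3g$ or in the dual lattice
$g^{-1}\Z^3$. This defines a function on $\mathcal X$, and $\hgt\gg1$.

\begin{lemma}\label{cusp}
For every $\phi\in\pi$ and $Y>0$,
$\int_{\hgt\geq Y}\hgt^2|\phi|^2\ll Y^{-1}\|\phi\|_2^2$.
\end{lemma}

\begin{proof}
By dyadic summation, it suffices to show that
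$\int_{\hgt\geq Y}|\phi|^2\ll Y^{-3}\|\phi\|_2^2$. Integrate $|\phi|^2$
against the number of primitive vectors of length at most $1/Y$ in
$\Z^3g$. Unfolding and applying Parseval's identity to \eqref{fourier},
we obtain a constant times
\[
\int_{O(3)}\int_{N_H\backslash H}\frac{|W_\phi(hk)|^2}{|\det h|}
\sum_{m^2n\leq|\det h|/Y^3}|A(m,n)|^2\,dh\,dk.
\]
This is $O(Y^{-3}\|\phi\|_2^2)$ by \eqref{RS}. The dual lattice is
treated in the same way, using the dual form of $f$.
\end{proof}

Each $u_j$ with $t_j=r$, and the Eisenstein series of parameter $r$,
generates a tempered principal series of $H$ with trivial central
character. Let $V$ be a smooth vector in its Whittaker model for the
character $e(-x)$, and put $\|V\|^2=\int|V(a(y))|^2d^\times y$. This
norm is $H$-invariant.

For any $\varphi\in C_c^\infty(0,\infty)$ there is a $V$ with
$V(a(-\xi)w_0)=\varphi(\xi)$ for all $\xi\neq0$. Since
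$w_0\bar n(p)=n(-p)w_0$, the local functional equation \cite[\S5]{JL}
gives, for real $v$,
\begin{equation}\label{lfe}
\int_0^\infty V(a(y)\bar n(p))y^{iv}d^\times y
=\pm\gamma_r(v)\int_0^\infty\varphi(\xi)e(-p\xi)\xi^{-iv}d^\times\xi.
\end{equation}
The sign is the parity of the form, and
\[
\gamma_r(v)=\pi^{-1}(2\pi)^{-2iv}\cosh(\pi r)\,
\Gamma(\tfrac12+iv+ir)\Gamma(\tfrac12+iv-ir).
\]
We have $|\gamma_r(v)|\leq1$. If $r$ is large and $|t|\leq3r/4$, then
$|\gamma_r(t)|\gg1$, and Stirling's formula gives
\begin{equation}\label{stirling}
\gamma_r(t+v)=\gamma_r(t)\Big(\frac{r^2-t^2}{4\pi^2}\Big)^{iv}
+O\Big(\frac{1+v^2}{r}\Big).
\end{equation}
We also use the bound
\begin{equation}\label{Vbound}
V(a(y)k)\ll\mathcal S(V)|y|^{1/2-\eps}\qquad(k\in O(2)),
\end{equation}
where $\mathcal S$ is a Sobolev norm of fixed degree \cite[\S3.2]{MV}.

Fix $t\in\R$. For $\phi\in\pi$ and $h_0\in SL(2,\R)$ put
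\[
\mathcal Z(\phi,V)=\int_{N_H\backslash H}W_\phi(h)V(h)|\det h|^{it}dh,
\qquad
P_\phi(h_0)=\int_0^\infty\phi(\mu h_0)\mu^{2it}d^\times\mu.
\]
The first integral converges absolutely by the gauge estimate and
\eqref{Vbound}. The second is a bounded function on
$SL(2,\Z)\backslash SL(2,\R)$, since $\phi$ decays rapidly. For an
interval $\mathcal I$, let
\[
\mathcal M(\mathcal I)=\sum_{t_j\in\mathcal I}|L(\tfrac12+it,f\times u_j)|^2
+\int_{\mathcal I}|L(\tfrac12+it+ir,f)L(\tfrac12+it-ir,f)|^2dr.
\]

\begin{lemma}\label{bessel}
Let $\mathcal I\subset[T/2,2T]$, $\phi\in\pi$ and $\beta>0$. Suppose
that each of the above representations with $r\in\mathcal I$ contains a
$V\neq0$ with $|\mathcal Z(\phi,V)|^2\geq\beta\|V\|^2$. Then
$\mathcal M(\mathcal I)\ll T^\eps\beta^{-1}\|P_\phi\|_2^2$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the form in the representation of $u_j$ with Whittaker
coefficient $V$. Unfolding with \eqref{fourier} and continuing
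analytically shows that $\int P_\phi\Psi$ is an absolute constant times
$L(1/2+it,f\times u_j)\mathcal Z(\phi,V)$. The same holds for Eisenstein
series, with the product of the two $GL(3)$ $L$-functions.

In the Plancherel formula for $SL(2,\Z)\backslash SL(2,\R)$, the squared
norm of $\Psi$ is an absolute constant times
$L(1,\mathrm{Sym}^2u_j)\|V\|^2$ or $|\zeta(1+2ir)|^2\|V\|^2$
\cite[\S2.2]{MV}. Both factors are $O(T^\eps)$, the first by Iwaniec
\cite{Iw}. The lemma now follows from Bessel's inequality.
\end{proof}

\section{Estimates for the archimedean integral}

Let $T$ be large and $|t|\leq2T/3$. Define $\rho\asymp T^{1/5}$ and the
other parameters by
\[
Z=\frac{T^2-t^2}{4\pi^2}=\rho^{10},\qquad\delta=\rho^{-2},\qquad
z=-\frac{t}{\pi\rho^4}\ll\rho.
\]
Put $D=\diag(\rho^8,\rho^4,1)\in H$ and
\[
g_0=\begin{pmatrix}1&0&\rho^2\\0&1&z\\0&0&1\end{pmatrix},\quad
E=\begin{pmatrix}0&0&0\\1&0&0\\0&1&0\end{pmatrix},\quad
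n_\tau=\begin{pmatrix}1&\delta\tau_1&\delta\tau_3\\
0&1&\delta\tau_2\\0&0&1\end{pmatrix}.
\]
The matrices $1+s_1E+s_2E^2$ form a group that commutes with $E$. Let
\[
\K_c=\{1+s_1E+s_2E^2+\Xi:\ |s_1|,|s_2|\leq c,\ |\Xi_{ij}|\leq c\delta\}.
\]
We fix a small absolute constant $c>0$, so that in particular
$\K_c\K_c^{-1}\subset\K_1$. The constants in $O(c)$ and $O(c\delta)$
below are absolute.

Fix a smooth $\Omega\geq0$ of integral $1$, supported in $[-c,c]^3$. Our
test vector is
\[
\phi=\int\Omega(\tau)\,e\Big(-\frac{\tau_1+\tau_2}{\delta}\Big)
\pi(n_\tau D^{-1})\phi_0\,d\tau.
\]
For $\kappa\in\K_c$ and $h\in H$ put $W_\kappa(h)=W_\phi(hD\kappa)$. We
first show that all these functions have the same shape.

\begin{lemma}\label{shape}
Uniformly for $\kappa\in\K_c$, we have $W_\kappa=W^0+W^1$ with
$W^1\ll T^{-B}\mathcal G$. In the coordinates $h=\zeta a(y)\bar n(p)$,
the function $W^0$ is supported in
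\begin{equation}\label{box}
|\zeta-1|\leq\delta\rho^\eps,\qquad|y-1|\leq\delta\rho^\eps,\qquad
|p|\leq\delta^3\rho^\eps,
\end{equation}
and
$\partial_\zeta^i\partial_y^j\partial_p^kW^0\ll_{i,j,k}\delta^{-i-j-3k}$.
There is a constant $\chi_\kappa$ of modulus $1$ such that
\begin{equation}\label{value}
|W^0(\zeta a(y))-\chi_\kappa|\leq1/4\qquad
\text{for }|\zeta-1|,|y-1|\leq\delta.
\end{equation}
Moreover $\|\phi\|_2^2\ll T^\eps\delta^5$.
\end{lemma}

\begin{proof}
Near the identity, each matrix is a product of an upper unipotent and a
lower triangular matrix, both depending smoothly on it. For $\tau=O(c)$
write $\kappa n_\tau=n_{\tau'}b$ in this way. The matrix $\kappa n_\tau$
is within $O(c\delta)$ of the lower triangular matrix $1+s_1E+s_2E^2$.
Hence
\[
\tau'=O(c),\qquad b=1+s_1E+s_2E^2+O(c\delta).
\]
The Jacobian matrix of $\tau\mapsto\tau'$ is $1+O(c)$, and the higher
derivatives of this map are $O(\delta)$.

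Let $\vartheta(\tau)=(\tau_1'+\tau_2'-\tau_1-\tau_2)/\delta$ and
$U_i=n_\tau^{-1}\partial n_\tau/\partial\tau_i=O(\delta)$. The functional
$U\mapsto\tr(EU)=U_{12}+U_{23}$ vanishes on lower triangular matrices,
and its restriction to $N$ is a homomorphism. Differentiating
$\kappa n_\tau=n_{\tau'}b$ therefore gives
\[
\partial\vartheta/\partial\tau_i
=\delta^{-2}\tr\big((b^{-1}Eb-E)U_i\big)=O(c).
\]
The higher derivatives of $\vartheta$ are $O(1)$.

Put $\chi_\kappa=e(\vartheta(0))$, change variables to $\tau'$, and drop
the prime. We obtain
\begin{equation}\label{Wk}
W_\kappa(h)=\chi_\kappa\int\Omega_\kappa(\tau)\,
e\Big(\frac{h_{21}\tau_3}{\delta^3}+\frac{(h_{22}-1)\tau_2}{\delta}
-\frac{\tau_1}{\delta}\Big)W_0\big(h\,n(\tau_1/\delta)b_\tau\big)d\tau.
\end{equation}
Here $b_\tau=DbD^{-1}=1+O(\delta)$. The function $\Omega_\kappa$ is
supported in $\tau=O(c)$, with $\int|\Omega_\kappa|=1$ and
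$\int\Omega_\kappa=1+O(c)$. Both $b_\tau$ and $\Omega_\kappa$ have
bounded derivatives of each order.

Integrate by parts in $\tau_2$ or $\tau_3$ and use \eqref{gauge}. This
gives $W_\kappa\ll T^{-B}\mathcal G$ unless $\zeta$ and $p$ satisfy
\eqref{box} with half the stated bounds. In that range we have, with
$x=\tau_1/\delta$,
\begin{equation}\label{W0}
W_0(h\,n(x)b_\tau)=e\Big(\frac{xy}{1+px}\Big)
W_0\Big(\zeta a(y)\begin{pmatrix}(1+px)^{-1}&0\\p&1+px\end{pmatrix}
b_\tau\Big).
\end{equation}
If $|y-1|\geq\delta\rho^\eps/2$, the phase $xy/(1+px)-x$ has
$\tau_1$-derivative of size $|y-1|/\delta$, and its higher derivatives
are $O(|y|\delta\rho^\eps)$. Integration by parts in $\tau_1$ again
gives $W_\kappa\ll T^{-B}\mathcal G$.

Let $W^0$ be $W_\kappa$ times a smooth cutoff to \eqref{box} that equals
$1$ on the box of half the size. The derivative bounds follow from
\eqref{Wk} and \eqref{W0}. In the range of \eqref{value}, the total
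phase is $O(c)$ and the last factor in \eqref{W0} is $1+O(\delta)$. This
proves \eqref{value} for small $c$. The bound for
$\|\phi\|_2=\|\pi(D\kappa)\phi\|_2$ follows from \eqref{RS}, as
$\mathcal G$ is square integrable on $N_H\backslash H$.
\end{proof}

Put $\phi_\kappa=\pi(Dg_0\kappa)\phi$ and
$\mathcal I=[T-c_1T^{3/5},T+c_1T^{3/5}]$. We take the absolute constant
$c_1>0$ so small that $Z_r=(r^2-t^2)/(4\pi^2)$ satisfies
$|Z_r/Z-1|\leq\delta/3$ for all $r\in\mathcal I$.

\begin{lemma}\label{lower}
For every $\kappa\in\K_c$, the hypothesis of Lemma \ref{bessel} holds
for $\phi_\kappa$ and $\mathcal I$ with $\beta\gg\delta Z^{-2}$.
\end{lemma}

\begin{proof}
The last column of $Dg_0D^{-1}$ is $(Z,-t/\pi,1)^{\mathsf T}$. Hence
\[
W_{\phi_\kappa}(h)=e(Zh_{21}-th_{22}/\pi)W_\kappa(h).
\]
Let $\Theta(\zeta)=2t(\log\zeta-\zeta)$, and fix a nonzero smooth
$\Omega_1\geq0$ supported in $[-1/3,1/3]$. We take the $V$ that
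corresponds to
\[
\varphi(\xi)=\xi^{it}e^{-i\Theta(\zeta_0)}
\Omega_1\big((\zeta_0-1)/\delta\big),\qquad\zeta_0=\xi/Z.
\]
Then $\|V\|^2\asymp\delta$. The Lie algebra acts on $\varphi$ by
differential operators whose coefficients are polynomials in $r$ and
$\xi^{\pm1}$, so $\mathcal S(V)\ll T^{O(1)}$. By \eqref{Vbound}, $W^1$
contributes $O(T^{-B})$ to $\mathcal Z(\phi_\kappa,V)$.

For $W^0$ we use Mellin inversion in $y$ and then \eqref{lfe}. This gives
\begin{equation}\label{Zformula}
\mathcal Z(\phi_\kappa,V)=\pm\frac1{2\pi}\int_0^\infty\int_\R
\varphi(\xi)\xi^{-it-iv}\gamma_r(t+v)\widetilde J(v,\xi)\,dv\,d^\times\xi
+O(T^{-B}),
\end{equation}
where $\widetilde J(v,\xi)=\int_0^\infty J(y,\xi)y^{-iv}d^\times y$ and
\[
J(y,\xi)=\iint\frac{W^0(\zeta a(y)\bar n(p))e^{i\Theta(\zeta)}}{\zeta y}\,
e\big(Zp(\zeta-\zeta_0)\big)\,dp\,d\zeta.
\]
Since $Z\delta^3=\rho^4$, the $p$-integral is
$\ll\rho^\eps\delta^3(1+\rho^4|\zeta-\zeta_0|)^{-B}$, and each
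$y$-derivative costs a factor $1/\delta$. Therefore
\begin{equation}\label{Jtilde}
\widetilde J(v,\xi)\ll\rho^\eps Z^{-1}\delta(1+\delta|v|)^{-B}.
\end{equation}

On \eqref{box} we have $\Theta'\ll T\delta\rho^\eps\ll\rho^{3+\eps}$. So
replacing $\zeta$ by $\zeta_0$ in the fraction changes $J$ by
$O(Z^{-1}\rho^{-1+\eps})$. Fourier inversion then gives
\[
J(y,\xi)=\frac{e^{i\Theta(\zeta_0)}}{Z}
\big(W^0(\zeta_0a(y))+O(\rho^{-1+\eps})\big).
\]

Now insert \eqref{stirling} into \eqref{Zformula}. By \eqref{Jtilde},
its error term contributes
$\ll\rho^\eps Z^{-1}\delta^{-2}/T\ll Z^{-1}\rho^{-1+\eps}$ to the
$v$-integral. Its main term produces $J(Z_r/\xi,\xi)$. Thus
\[
\mathcal Z(\phi_\kappa,V)=\pm\frac{\gamma_r(t)}{Z}\int
\Omega_1\Big(\frac{\zeta_0-1}{\delta}\Big)
\Big(W^0\big(\zeta_0a(Z_r/\xi)\big)+O(\rho^{-1+\eps})\Big)d^\times\xi.
\]
Here $|Z_r/\xi-1|\leq\delta$, so \eqref{value} gives
$|\mathcal Z(\phi_\kappa,V)|\gg\delta/Z$.
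\end{proof}

Right translation by $D\in H$ does not change the norm of the period.
Lemmas \ref{bessel} and \ref{lower} therefore give
\begin{equation}\label{reduction}
\mathcal M(\mathcal I)\ll T^\eps\delta^{-1}Z^2
\|P_{\pi(g_0\kappa)\phi}\|_2^2\qquad\text{for every }\kappa\in\K_c.
\end{equation}

\section{Estimates for the period}

We now average \eqref{reduction} over the image $\K$ of $\K_c$ in $G$.
The set $\K_c$ has volume $\asymp\delta^7$ in $GL(3,\R)$, and it meets
each orbit of the scalars in a set of measure $O(\delta)$. Hence
\begin{equation}\label{volK}
\vol(\K)\gg\delta^6.
\end{equation}

Suppose that $h\in H$ and that $g_0^{-1}hg_0$ is proportional to an
element of $\K_1$. Its last row is $(0,0,1)$, so
$g_0^{-1}hg_0=1+O(\delta)$. This means that $h-1=O(\delta)$ and
$(h-1)(\rho^2,z)^{\mathsf T}=O(\delta)$. Such $h$ form a set of measure
$O(\delta^4\rho^{-4})$. It follows that for every $g\in G$,
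\begin{equation}\label{volH}
\vol\{h\in H:\ g\in hg_0\K\}\ll\delta^4\rho^{-4}=\delta^6.
\end{equation}

Let $\Gamma\subset SL(3,\Z)$ be the principal congruence subgroup of
level $3$, and let $\Gamma_H=\Gamma\cap H$. Working with $\Gamma$ will
supply the condition $k_1k_2\neq0$ in \eqref{c1}. For $\mu_0>0$ put
\begin{gather*}
H_{\mu_0}=\{\mu\mu_0h_0:\ 1\leq\mu\leq2,\ h_0\in SL(2,\R)\},\\
m(g)=\#\{\gamma\in\Gamma_H\backslash\Gamma:\ \gamma g\in H_{\mu_0}g_0\K\}.
\end{gather*}
The function $m$ is left $\Gamma$-invariant, and $m\geq1$ on
$H_{\mu_0}g_0\K$. Let $\eta=\rho\mu_0^{2/3}$, and let $\alpha_0$ be as
in Proposition \ref{count}.

\begin{lemma}\label{mult}
Let $h_0\in SL(2,\R)$ and $\kappa\in\K_c$. Put
$g_\mu=(\mu\mu_0h_0)g_0\kappa$ and
$\alpha=\min_{1\leq\mu\leq2}\hgt(g_\mu)$. Then $\alpha\gg\alpha_0$ and
\[
\int_1^2m(g_\mu)\,d\mu\ll\rho^\eps\alpha_0\alpha^2.
\]
\end{lemma}

\begin{proof}
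Let $h=\mu\mu_0h_0$ and
$Q=\mu_0h_0\left(\begin{smallmatrix}\rho^2&0\\z&\rho\end{smallmatrix}\right)$.
The lattice $\Lambda=\Z^2Q$ has covolume $\eta^3$, and its dual is
$\Lambda^*=Q^{-1}\Z^2$. To an integer row $(\mathbf m,k_1)$ and an
integer column $(\mathbf n,k_2)^{\mathsf T}$ we attach $x=\mathbf mQ$
and $y=Q^{-1}\mathbf n^{\mathsf T}$. Put $\lambda=k_1+\mu x_1$ and
$\lambda'=k_2-y_1/\mu$. Direct multiplication gives
\begin{align}
(\mathbf m,k_1)hg_0&=\big(\mu(x_1-zx_2/\rho)/\rho^2,\ \mu x_2/\rho,\
\lambda\big),\label{row}\\
(hg_0)^{-1}(\mathbf n,k_2)^{\mathsf T}&=
\big(-\rho^2\lambda',\ -z\lambda'+\rho y_2/\mu,\ k_2\big)^{\mathsf T}.
\label{col}
\end{align}

We first check the hypotheses on the lattices. Take $\mu$ with
$\hgt(g_\mu)=\alpha$. The matrices $\kappa^{\pm1}$ are bounded and
$(\det h)^{1/3}\asymp\eta/\rho$. So every nonzero vector \eqref{row} has
length $\gg\eta/(\alpha\rho)$, and every nonzero vector \eqref{col} has
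length $\gg\rho/(\alpha\eta)$. The choice $x=y=0$, $k_1=k_2=1$ gives
$\alpha\gg\alpha_0$. The choice $k_1=k_2=0$ gives
\[
|x_1|+\frac{|x_2|}{\rho}\gg\frac{\eta}{\alpha\rho},\qquad
|y_1|+\frac{|y_2|}{\rho}\gg\frac{1}{\alpha\rho\eta}
\]
for all nonzero $x\in\Lambda$ and $y\in\Lambda^*$. The map
$x\mapsto\eta^{-3}(x_2,-x_1)$ is a bijection from $\Lambda$ to
$\Lambda^*$, and it turns these two bounds into \eqref{minima}.

Now let $\gamma$ be counted by $m(g_\mu)$, for any $\mu\in[1,2]$. Let
$(\mathbf m,k_1)$ be its last row, and let $(\mathbf n,k_2)^{\mathsf T}$
be the last column of $\gamma^{-1}$. These determine the coset
$\Gamma_H\gamma$. Their product is $k_1k_2+x_1y_1+x_2y_2=1$, and
$k_1\equiv k_2\equiv1\pmod3$.

In $GL(3,\R)$ we have $\gamma hg_0=\lambda_0\cdot(h_1g_0\kappa')$, where
$h_1\in H_{\mu_0}$, $\lambda_0$ is a scalar, and
$\kappa'=1+s_1E+s_2E^2+O(\delta)\in\K_1$. Taking determinants gives
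$0<\lambda_0\asymp1$. The last row of $\gamma hg_0$ is \eqref{row}, and
the last column of its inverse is \eqref{col}. These vectors therefore
equal
\[
\lambda_0(s_2,s_1,1)+O(\delta)
\]
and
\[
\lambda_0^{-1}\kappa'^{-1}(-\rho^2,-z,1)^{\mathsf T}
=\lambda_0^{-1}\big(-\rho^2+O(1),\ -z+s_1\rho^2+O(1),\ O(\rho^2)
\big)^{\mathsf T},
\]
respectively. Comparing entries, we find $x_1,y_1\ll\rho^2$ and
\begin{align*}
\lambda&=\lambda_0+O(\rho^{-2}),&
\mu x_2&=\lambda_0s_1\rho+O(\rho^{-1}),\\
\lambda'&=\lambda_0^{-1}+O(\rho^{-2}),&
y_2/\mu&=\lambda_0^{-1}s_1\rho+O(\rho^{-1}).
\end{align*}
These imply \eqref{c1} and \eqref{c2}. Hence $m(g_\mu)\leq R(\mu)$, and
Proposition \ref{count} applies.
\end{proof}

Define a function $\Phi$ on $\Gamma\backslash G$ by
$\Phi=\alpha_0\hgt^2|\phi|^2/m$ where $m\geq1$, and $\Phi=0$ elsewhere.
By Lemma \ref{mult}, we have $\hgt\gg\alpha_0$ wherever $m\geq1$. The
same lemma and the Cauchy-Schwarz inequality give
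\[
\Big(\int_1^2|\phi(g_\mu)|\,d^\times\mu\Big)^2
\leq\int_1^2\frac{m(g_\mu)}{\alpha_0\hgt(g_\mu)^2}\,d^\times\mu
\int_1^2\Phi(g_\mu)\,d^\times\mu
\ll\rho^\eps\int_1^2\Phi(g_\mu)\,d^\times\mu.
\]
We integrate this over $h_0\in\Gamma_H\backslash SL(2,\R)$ and
$\kappa\in\K$. By \eqref{volH} and Lemma \ref{cusp},
\begin{align*}
\int_{\Gamma_H\backslash H_{\mu_0}}\int_\K\Phi(hg_0\kappa)\,d\kappa\,dh
&=\int_{\Gamma_H\backslash G}\Phi(g)
\vol\{h\in H_{\mu_0}:g\in hg_0\K\}\,dg\\
&\ll\delta^6\int_{\Gamma\backslash G}\Phi(g)m(g)\,dg
\ll\delta^6\|\phi\|_2^2.
\end{align*}
Together with \eqref{volK}, this shows that, uniformly in $\mu_0$,
\begin{equation}\label{dyadic}
\frac1{\vol(\K)}\int_\K\int_{\Gamma_H\backslash SL(2,\R)}
\Big(\int_{\mu_0}^{2\mu_0}|\phi((\mu h_0)g_0\kappa)|\,d^\times\mu\Big)^2
dh_0\,d\kappa\ll T^\eps\|\phi\|_2^2.
\end{equation}

The vector $\pi(g_0\kappa)\phi$ is an average of translates of $f$ by
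matrices which, with their inverses, have entries $T^{O(1)}$. The cusp
form $f$ is $O(\hgt^{-3})$, and
$\hgt(\mu h_0)\geq\max(\mu,1/\mu)^{2/3}$. Thus
\[
\phi((\mu h_0)g_0\kappa)\ll T^{O(1)}\min(\mu,1/\mu)^2.
\]
Up to an error $O(T^{-B})$, the integral defining
$P_{\pi(g_0\kappa)\phi}$ is therefore made up of $O(\log T)$ dyadic
ranges of $\mu$. By \eqref{dyadic} and Lemma \ref{shape}, the average of
$\|P_{\pi(g_0\kappa)\phi}\|_2^2$ over $\K$ is $O(T^\eps\delta^5)$. Now
\eqref{reduction} gives
\[
\mathcal M(\mathcal I)\ll T^\eps\delta^4Z^2=T^\eps\rho^{12}
\ll T^{12/5+\eps}.
\]

This holds for all large $T$ and all $|t|\leq2T/3$. If $|t|\leq T/2$, we
may apply it to $O(\log T)$ such intervals covering
$|r-T|\leq T^{3/5}\log T$. The rest of the spectrum contributes $O(1)$
to \eqref{second}, by the convexity bound, Weyl's law and the decay of
the Gaussian. Theorem \ref{main} follows. \qed

\end{document}
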